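\documentclass[12pt,leqno,twoside]{amsart}
\usepackage{amssymb}

\newtheorem*{theorem}{Theorem}
\newtheorem*{corollary}{Corollary}
\newtheorem{lemma}{Lemma}
\newtheorem{proposition}[lemma]{Proposition}

\def\cmc/{\textsc{cmc}}
\newcommand{\R}{\mathbb R}
\newcommand{\Sp}{\mathbb S}
\newcommand{\Hy}{\mathbb H}
\newcommand{\kk}{\mathbf k}
\newcommand{\nn}{\mathbf n}
\newcommand{\eps}{\varepsilon}
\newcommand{\ip}[2]{\langle #1,#2\rangle}
\DeclareMathOperator{\Div}{div}
\DeclareMathOperator{\Isom}{Isom}
\DeclareMathOperator{\tr}{tr}

\begin{document}

\title[Constant mean curvature surfaces with a mirror plane]
{Constant mean curvature surfaces\\ with a mirror plane}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We classify the complete constant mean curvature bigraphs of genus zero, with
bounded curvature and height, in Euclidean space and (for $H>1$) in hyperbolic
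space. They may have infinitely many ends, and they correspond to the simply
connected spherical cone surfaces. In every genus the cone surface determines
the bigraph. In particular, hyperbolic triunduloids are classified by triples
of points on the sphere, for each $H>1$.
\end{abstract}

\maketitle

A soap film enclosing a fixed volume has constant mean curvature (\cmc/).
We study complete \cmc/ surfaces with mean curvature $H>0$ in $\R^3$, or $H>1$
in $\Hy^3$. Following Alexandrov~\cite{al}, we call such a surface \emph{almost
embedded} when it is the boundary of a properly immersed solid into which the
mean curvature vector points.

In both spaces the basic noncompact examples are the \emph{unduloids}. These
are periodic embedded surfaces of revolution, one for each neck radius $r$ up
to the radius of the cylinder. In $\R^3$, scaled so that $H=1$, their
\emph{necksize} is $n=2\pi r$. In $\Hy^3$ we define it by
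\begin{equation}\label{neck}
 n=\pi\Bigl(1-\cosh r+\bigl(H+\sqrt{H^2-1}\bigr)\sinh r\Bigr).
\end{equation}
In either case $n$ increases with $r$ and ranges over $(0,\pi]$.

Every end of a properly embedded \cmc/ surface of finite topology converges
exponentially to an unduloid~\cite{kks,kkms}. We build a weak form of this into
our definition. A \emph{$k$-unduloid} is an almost embedded \cmc/ surface of
genus zero with $k$ ends, each a radial graph about the axis of an unduloid,
whose translates along that axis subconverge smoothly to translates of the
unduloid. It is \emph{coplanar} if it stays within bounded distance of a plane.
A \emph{triunduloid} ($k=3$) is always coplanar. In $\R^3$ this is due to
Meeks~\cite{mee}, and in $\Hy^3$ it holds because any three ideal points lie on
a circle.

Gro{\ss}e-Brauckmann, Kusner and Sullivan classified Euclidean triunduloids by
triples of points in $\Sp^2$~\cite{gks0,gks1}. They went on to classify
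Euclidean coplanar $k$-unduloids by \emph{$k$-point metrics}, the spherical
metrics on the disk whose completion adds $k$ points~\cite{gks2}. With Korevaar
and Ratzkin they showed that the classifying map is a
diffeomorphism~\cite{gkkrs}. Their existence proof rests on the
finite-dimensional moduli theory, and their uniqueness proof on an isometric
circle action peculiar to the Euclidean case. In $\Hy^3$, Schmitt, Kilian,
Kobayashi and Rossman~\cite{skkr} constructed immersed trinoids subject to
spherical triangle inequalities, and Raujouan~\cite{ra} constructed almost
embedded $k$-noids with small necks. We know of no earlier classification in
$\Hy^3$ with $H>1$ and $k\ge3$, and of none in either space that allows
infinitely many ends.

Here we treat both spaces, with no restriction on topology. Fix an oriented
totally geodesic plane $P$. Call it horizontal, and call the geodesics
perpendicular to it vertical. A \emph{bigraph} is a connected complete immersed
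\cmc/ surface $M$, with bounded curvature and at bounded distance from $P$,
such that
\begin{itemize}
\item reflection in $P$ lifts to an involution of $M$ fixing the points of $M$
in $P$, which form the \emph{mirror curves};
\item on the open upper half $M^+$, the mean curvature vector has negative
vertical component.
\end{itemize}
We identify bigraphs which differ by an element of $\Isom^+(P)$. Coplanar
$k$-unduloids are bigraphs, and so are their analogues of any genus
(see~\cite{kks,kkms} and Lemma~\ref{alex}).

A \emph{cone surface} is a connected oriented surface $D$ with a metric of
curvature one, whose completion adds a nonempty set of \emph{vertices} of the
following kind. For some $r_0\in(0,\pi)$ the $r_0$-balls about the vertices are
disjoint, and each is a spherical cone $dr^2+\sin^2r\,d\vartheta^2$ with total
angle in $(0,\infty]$. We identify cone surfaces related by an
orientation-preserving isometry.

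\begin{theorem}
Fix $H>0$ in $\R^3$, or $H>1$ in $\Hy^3$. The upper half of each bigraph $M$
carries a natural metric making it a cone surface $\Phi(M)$, with one vertex
for each mirror curve.
\begin{enumerate}
\item[(a)] The map $\Phi$ is injective. Each cone surface $D$ determines a
period homomorphism $\pi_1(D)\to\Isom^+(P)$, up to conjugacy, and $D$ lies in
the image of $\Phi$ exactly when this is trivial.
\item[(b)] Bigraphs of genus zero, with finitely or infinitely many ends,
correspond bijectively under $\Phi$ to simply connected cone surfaces.
\item[(c)] For $k\ge3$, the map $\Phi$ is a homeomorphism from the moduli space
of coplanar $k$-unduloids with cyclically labelled ends onto the connected
$(2k-3)$-manifold of $k$-point metrics. The necksizes are the distances between
consecutive vertices, developed into $\Sp^2$. In particular, triunduloids
correspond to triples of distinct labelled points in $\Sp^2$ modulo rotation,
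and form an open three-ball.
\end{enumerate}
\end{theorem}

In $\R^3$, part (c) is the theorem of~\cite{gks0,gks1,gks2}, and our $\Phi$
extends their map. What is new is (a) and (b) in both spaces, and (c) in
$\Hy^3$.

The idea is to regard the height of $M^+$ as a function on $\Phi(M)$.
In Section~\ref{s1} we define $\Phi$ and show that this function solves a
Dirichlet problem for spacelike graphs, with value zero at the vertices.
In Section~\ref{s2} we prove that the solution is unique. In Section~\ref{s3}
we solve the problem on every cone surface and show that the resulting surface
reflects smoothly across $P$. Section~\ref{s4} deduces~(c).

\section{The classifying map}\label{s1}

We rescale so that the ambient curvature is $-\eps^2$ and
$$H=\tfrac12(1+\eps^2),\qquad 0\le\eps<1 .$$
This covers every case of the theorem. Note that $H>\eps\ge\eps^2$.
Let $z$ be signed distance from $P$, and put $\kk=\partial_z$. We use the
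following functions of $z$, with $h=z$ when $\eps=0$:
$$h=\frac{\sinh\eps z}{\eps},\qquad t=\eps\tanh\eps z,\qquad
  m=\sqrt{1-t^2},\qquad T=\int_0^z m .$$
The ambient metric is $dz^2+h'^2g_P$. We have $t=\eps^2h/h'$ and
$t'=\eps^2-t^2=\eps^2/h'^2$. Moreover $\nabla_X\kk=t(X-\ip X\kk\kk)$, and the
ambient Hessian of $h$ is $\eps^2h$ times the metric.

Consider a surface with metric $g$, inward normal $\nu$ and shape operator $A$.
Write $A^\circ$ for the traceless part of $A$, and set
$$c=-\ip\nu\kk,\qquad s=\sqrt{1-c^2},\qquad N=h'c,\qquad \varphi=N-Hh .$$
Always $\Delta z=t(1+c^2)-c\tr A$. So where $c>0$, the surface is \cmc/ if and
only if
\begin{equation}\label{lapz}
 \Delta z=t(1+c^2)-2Hc=-(c-t)(1-tc)-t'c .
\end{equation}
On a \cmc/ surface we have $\nabla N=A\nabla h$, and with the Codazzi equation
we get
\begin{equation}\label{lap}
\begin{aligned}
 \Delta h&=2\eps^2h-2HN, &\qquad \Delta N&=2H\eps^2h-|A|^2N,\\
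 \nabla\varphi&=A^\circ\nabla h, & \Delta\varphi&=-|A^\circ|^2N .
\end{aligned}
\end{equation}
The use of $\varphi$ comes from the height estimates of Serrin~\cite{se}
and~\cite{kkms}.

\begin{lemma}\label{phi}
On the upper half of a bigraph, $\varphi\ge0$.
\end{lemma}

\begin{proof}
Suppose the infimum is $-a<0$. Move the points of a minimizing sequence into a
compact set by isometries of $P$. Since the curvature is bounded, we obtain a
complete connected limit surface. On its part $\{h>0\}$ we have $N\ge0$, so
$\varphi$ is superharmonic there, and it attains its minimum $-a$. The set of
these minimum points is open by the maximum principle. It is closed because
$Hh\ge a$ on it. Hence $N\ge0$ and $A^\circ\nabla h=0$ on the whole limit.
Umbilics are isolated unless $A^\circ\equiv0$, so the limit is a round sphere
or a level set of $h$. But $N$ changes sign on a sphere, and the level sets
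have mean curvature at most $\eps<H$.
\end{proof}

Wherever $z>0$ and $\varphi\ge0$, we have
\begin{equation}\label{ct}
 c-t\ge(H-\eps^2)\,h/h'>0 .
\end{equation}

On ambient vector fields along a \cmc/ surface, define the metric connection
$$\nabla'_Xw=\nabla_Xw+\ip\nu wX-\ip Xw\nu .$$
In the Gauss and Weingarten formulas this replaces $A$ by $A-I$. The tensor
$A-I$ is Codazzi, and $\det(A-I)=\det A-\eps^2$ is the Gauss curvature. So
$\nabla'$ is flat. It is the connection of a Euclidean Lawson
cousin~\cite{law}; for $\eps=0$ compare the spinning spheres of~\cite{kkr}.
A local parallel orthonormal frame gives isometries $R$ from the ambient
tangent spaces to $\R^3$. We put $G=R\kk\in\Sp^2$, and let $\sigma$ be the
pullback of the round metric by $G$. It does not depend on $R$.

To compute $\sigma$ where $c>0$, orient the surface by projection to $P$.
Identify horizontal vectors with complex numbers by means of a local unit
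horizontal field $v$. Let $\theta$ be the complex one-form giving the
horizontal part of a tangent vector, and let $\alpha=\ip{\nabla v}{iv}$ and
$\alpha'=\ip{\nabla'v}{iv}$. At any given point we can choose $v$ and an
orthonormal coframe $e^1$, $e^2=*e^1$ so that $dz=se^2$ and $\theta=e^1+ice^2$.
The definition of $\nabla'$ then gives $\nabla'\kk=-\omega v$, where
\begin{equation}\label{omega}
 \omega=i{*\theta}-t\theta=(c-t)e^1+i(1-tc)e^2,
 \qquad\text{and}\qquad \alpha'=\alpha+*dz .
\end{equation}
Thus $\sigma=|\omega|^2$. By~\eqref{ct} this is a spherical metric on the upper
half of a bigraph, and we define
$$\Phi(M)=(M^+,\sigma).$$
When $\eps=0$ the stretch factors are $c$ and $1$. After rescaling, these are
the stretch factors of the Hopf projection of the minimal cousin, so $\Phi$
agrees with the map of~\cite{gks2}.

Since $(1-tc)^2-(c-t)^2=m^2s^2$, we have
\begin{equation}\label{conf}
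 \sigma-dT^2=(c-t)^2g .
\end{equation}
So the graph of $T$ is spacelike for the Lorentzian metric $\sigma-dT^2$.
The function $W=(1-|\nabla T|_\sigma^2)^{-1/2}$ satisfies
\begin{equation}\label{W}
 W=\frac{1-tc}{c-t},\qquad\text{or equivalently}\qquad c=\frac{1+tW}{W+t}.
\end{equation}
From now on we regard $z$, and hence $h$, $t$, $t'$ and $m$, as functions
of~$T$.

\begin{proposition}\label{local}
On a \cmc/ surface with $z>0$ and $c>t$, the function $T$ solves
\begin{equation}\label{pde}
 QT:=\Div_\sigma(W\nabla T)=-F,\qquad F=m+\frac{t'(1+t^2+2tW)}{m^3}.
\end{equation}
Conversely, let $T>0$ be a solution with $|\nabla T|<1$ on a simply connected
oriented spherical surface. Then $\sigma$ and $T$ arise from a \cmc/ immersion
with $c>t$, which is unique up to $\Isom^+(P)$.
\end{proposition}

For $\eps=0$ the equation is $QT=-1$. In that case the proposition is the
composition of Lawson's correspondence with the Calabi-type duality of
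Lee~\cite{lee}; see also~\cite{man}.

\begin{proof}
Given $\sigma$ and $T$, we can take \eqref{W} and \eqref{conf} as definitions
of $c\in(t,1]$ and $g$. The Laplacian of $T$ in the metric $\sigma-dT^2$ is
$W\,QT$. Therefore, with $\Delta=\Delta_g$,
$$\Delta T=(c-t)(1-tc)\,QT,\qquad m\,\Delta T=m^2\Delta z-tt's^2 .$$
We also have $m^2c+ts^2=(c+t)(1-tc)$ and
$(c+t)/(c-t)=(1+t^2+2tW)/m^2$. Hence \eqref{lapz} and \eqref{pde} are both
equivalent to
\begin{equation}\label{lapT}
 m\,\Delta T=-(1-tc)\bigl(m^2(c-t)+t'(c+t)\bigr).
\end{equation}
This proves the first statement.

For the converse, let $\omega$ be a local complex orthonormal coframe for
$\sigma$, with connection form $\alpha'$. Writing $dA$ for the area form of
$g$, we have
$$d\omega+i\alpha'\wedge\omega=0,\qquad d\alpha'=-(c-t)(1-tc)\,dA .$$
By~\eqref{omega} we are forced to put $\theta=(i{*\omega}+t\omega)/m^2$ and
$\alpha=\alpha'-*dz$. In frames adapted to a given point, we again have
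$dz=se^2$ and $\theta=e^1+ice^2$. The forms $\theta/h'$ and $\alpha$ come from
a framed map to $P$ exactly when they satisfy the structure equations of $P$,
which read
\begin{equation}\label{struct}
 d\alpha=t'c\,dA,\qquad
 d\theta+i\alpha\wedge\theta=t\,dz\wedge\theta=-ts\,dA .
\end{equation}
The first of these is~\eqref{lapz}.

For the second, the graph map is conformal by~\eqref{conf}, so its tension
field is normal to the graph. It thus equals
$(\Delta T)(\nabla^\sigma T+\partial_T)$. In our frame
$\nabla^\sigma T=ims/(1-tc)$, so \eqref{lapT} gives
$$d{*\omega}+i\alpha'\wedge*\omega=-is\bigl(m^2(c-t)+t'(c+t)\bigr)\,dA .$$
Applying $d+i\alpha'\wedge$ to $m^2\theta=i{*\omega}+t\omega$, we find
$$m^2(d\theta+i\alpha'\wedge\theta)+2tt's\,dA
  =s\bigl(m^2(c-t)+t'(c+t)-t'(c-t)\bigr)\,dA .$$
That is, $d\theta+i\alpha'\wedge\theta=s(c-t)\,dA$. Subtracting
$i{*dz}\wedge\theta=sc\,dA$ gives~\eqref{struct}.

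We obtain a map $y$ to $P$, unique up to $\Isom^+(P)$. The immersion $(y,z)$
has metric $|\theta|^2+dz^2=g$ and angle function $c$. It is \cmc/
by~\eqref{lapz}, and its spherical metric is $\sigma$ by~\eqref{omega}.
\end{proof}

On a cone surface let $\rho$ be the distance to the set of vertices. It is
realized by a geodesic, and $\rho\le\pi$ because longer geodesics do not
minimize. We call a smooth solution of~\eqref{pde} \emph{admissible} if
$$|\nabla T|<1,\qquad 0<T\le\rho,\qquad \varphi\ge0,$$
where $\varphi$ is computed from $T$ using~\eqref{W}.

\begin{proposition}\label{cone}
If $M$ is a bigraph, then $\Phi(M)$ is a cone surface with one vertex for each
mirror curve, and $T$ is admissible. The surface $M$ has genus zero if and only
if $\Phi(M)$ is simply connected.
\end{proposition}

\begin{proof}
Points of $M^+$ with small height are uniformly close to $\partial M^+$.
Otherwise, on a limit surface, $h$ would have an interior local minimum $0$
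with $N=1$, contradicting $\Delta h=-2H$. Now $c=0$ on $\partial M^+$ and
$|\nabla c|\le|A|+\eps$, so $c\to0$ uniformly as $z\to0$. For small $z_0$, the
gradient lines of $z$ therefore identify $\{0\le z\le z_0\}$ with
$\partial M^+\times[0,z_0]$.

Pass to the universal cover of one of these collars. By~\eqref{omega}, the map
$G$ is a constant $p$ on the mirror curve, and leaves $p$ with unit speed along
each gradient line. Its second derivatives are bounded. After decreasing $z_0$
uniformly, the distance $r$ from $G$ to $p$ thus satisfies
$\frac12\le\partial r/\partial z\le2$. Hence $\{0<r<z_0/4\}$ is a strip, which
$G$ maps locally isometrically to a punctured disk. By~\eqref{ct}, the metrics
$\sigma$ and $g$ are comparable wherever $z$ is bounded away from zero. So
paths lift, and this map is a universal covering. The strip is therefore a cone
of infinite angle. For a closed mirror curve we divide it by a rotation.

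The same comparison of metrics shows that the tips of these cones are the only
completion points. Since $T$ tends to zero there and $|\nabla T|<1$, we have
$T\le\rho$.

If $M^+$ is simply connected, its double has genus zero. Conversely, suppose
$M$ has genus zero. A simple closed curve in $M^+$ then separates $M$, and one
side misses the closed lower half. That side also misses the thin collars, so
its closure is complete for $\sigma$. It lies within distance $\pi$ of the
curve, since $\rho\le\pi$. So it is compact, and hence a disk.
\end{proof}

\section{Injectivity}\label{s2}

We begin with interior estimates. The elliptic operator $Q$ has the form
$a^{ij}(\nabla T)\nabla_i\nabla_jT$. Positive solutions of~\eqref{pde} satisfy
$QT\le-2\beta$, where $\beta=\frac12\sqrt{1-\eps^2}$. For $a\ge0$, define
radial functions on a spherical cap or cone by
$$u_a(r)=\int_0^r\frac{p_a}{\sqrt{1+p_a^2}},\qquad
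  p_a(r)=\frac{a-\beta(1-\cos r)}{\sin r}.$$
Then $Qu_a=(p_a\sin r)'/\sin r=-\beta$, so $T-u_a$ has no local minimum where
$u_a$ is smooth. The function $u_0$ is smooth at the origin and negative
elsewhere. For $a>0$ we have $u_a(r)/r\to1$ as $r\to0$.

\begin{lemma}\label{interior}
Let $T$ solve~\eqref{pde} on a spherical cap of radius $\delta$, with
$0<T\le\pi$ and $\varphi\ge0$. At the center, $1/T$, $W$ and each derivative of
$T$ are bounded in terms of $\delta$ and $\eps$.
\end{lemma}

\begin{proof}
Comparison with $u_0$ gives $T\ge-u_0(\delta/2)$ on the concentric cap of
radius $\delta/2$. Then \eqref{ct} and \eqref{W} bound $W$ there. The equation
is thus uniformly elliptic, and the interior gradient H\"older and Schauder
estimates~\cite[Ch.~6,~13]{gt} apply.
\end{proof}

Suppose $T$ is admissible and $\rho(x_j)$ is bounded away from zero. Pull $T$
back to spherical caps by the exponential maps at the points $x_j$. By the
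lemma, a subsequence converges smoothly to a positive solution on the open cap
of radius $\lim\rho(x_j)$. We call this \emph{passing to a limit at $x_j$}.

\begin{proposition}\label{unique}
A cone surface carries at most one admissible solution.
\end{proposition}

\begin{proof}
Suppose $T_1$ and $T_2$ are admissible, with $T_1>T_2$ somewhere.

First let $\eps=0$. Along a maximizing sequence for $T_1-T_2$, the distance
$\rho\ge T_1$ is bounded below, so we may pass to a limit. Both functions solve
$QT=-1$. By the strong maximum principle, $T_1-T_2$ is a positive constant on
the limit cap. But $T_1\to0$ along the limit of the radii leading to a nearest
vertex, a contradiction.

For $\eps>0$ this argument fails, because $F$ can increase with $T$. We compare
the two solutions at different points instead.

\emph{A two-point maximum.}
Put $\zeta_i=\arcsin\tanh\eps z_i$. Since $d\zeta/dT=\eps/(h'm)\le\eps$, we
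have $\zeta_i\le\eps\rho$. Consider all geodesic segments in $D$, from a point
$x$ to a point $y$, whose length satisfies $0\le r<\zeta_1(x)-\zeta_2(y)$.
For these set
\begin{align*}
 Z&=\cosh\eps z_1(x)\cosh\eps z_2(y)\cos r-\sinh\eps z_1(x)\sinh\eps z_2(y)\\
  &=1+\frac{\cos r-\cos(\zeta_1(x)-\zeta_2(y))}{\cos\zeta_1(x)\cos\zeta_2(y)} .
\end{align*}
Then $1<\sup Z<\infty$. Along a maximizing sequence $\zeta_1(x_j)$, and hence
$\rho(x_j)$, is bounded away from zero. Also $r_j\le\eps\rho(x_j)$, with
$\eps<1$. Passing to a limit at $x_j$, we get two solutions on an open cap in
$\Sp^2$, and a pair $(x,y)$ of its points at which $Z$ equals the supremum.
Since $Z>1$ there, the constraint on $r$ is still strict. So $(x,y)$ is a local
maximum of $Z$. We will show this is impossible.

\emph{The linear model.}
Rescale the ambient space to be the unit hyperboloid in $\R^{3,1}$, and put
$\mu=1/\eps>1$. Each solution gives an immersion $f$ with mean curvature
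$\frac12(\mu+1/\mu)$, and the last two terms in $\nabla'$ acquire a factor
$\mu$. Choose the frame $R$ so that $G$ is the inclusion of the cap in
$\Sp^2\subset\R^3\subset\R^{3,1}$. Extend $R$ to a Lorentz transformation by
$Rf=o$, where $o$ is a fixed unit timelike vector orthogonal to $\R^3$.

The unit normal of $P$ is the constant vector
$\nn=(\cosh\eps z)\kk-(\sinh\eps z)f$. Its image is
$$Y=R\nn=(\cosh\eps z)G-(\sinh\eps z)o,$$
and so $Z=\ip{Y_1(x)}{Y_2(y)}$.

Write $(a\wedge b)w=\ip bwa-\ip awb$, and set
$$\xi=-(f+\mu\nu),\qquad \eta=\mu f+\nu .$$
The vector $\eta$ is timelike, and is orthogonal to $\xi$ and to the tangent
plane. The definition of $\nabla'$ says that $dR(X)=R\,(\xi\wedge X)$. Hence
$$dY(X)=R\bigl(\ip X\nn\xi-\ip\xi\nn X\bigr),\qquad
  \ip\xi\nn=\mu h'(c-t)>0 .$$
So $dY$ is injective, and the orthogonal complement of its image is spanned by
$Y$ and $R\eta$.

Let $B_l=\xi\wedge e_l$ for an orthonormal tangent basis $e_1,e_2$. The map
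$d\xi=\mu A-I$ is symmetric, so $\sum d\xi(e_l)\wedge e_l=0$. Since
$\Delta f=2f+(\mu+1/\mu)\nu$, we get
\begin{equation}\label{lapY}
 \Delta Y=R(B_1^2+B_2^2+E)\nn,\qquad
 E=\xi\wedge\Delta f=(\mu-1/\mu)\,f\wedge\nu .
\end{equation}

\emph{First derivatives.}
Let $\nu_i,\xi_i,\eta_i$ denote the images of $\nu,\xi,\eta$ under $R_1(x)$ for
$i=1$, and under $R_2(y)$ for $i=2$. Since $Z>1$, the unit vectors $Y_1,Y_2$
span a Lorentzian plane $L$, and they lie in the same component of its
spacelike cone. Choose $w$ in that component with $\ip wo=0$.

Because $(x,y)$ is critical, $Y_2$ lies in the span of $Y_1$ and $\eta_1$.
Thus $\eta_1\in L$, and likewise $\eta_2\in L$. The functional
$\ip{\xi_i}\cdot$ on $L$ vanishes on the timelike vector $\eta_i$ and is
positive on $Y_i$. So it is positive on $w$, which means $\ip{\nu_i}w<0$.
Now $\nu_1-\nu_2=\eta_1-\eta_2$ lies in $L\cap o^\perp=\R w$. It is also
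orthogonal to $\nu_1+\nu_2$, whereas $w$ is not. Hence $\nu_1=\nu_2$.

\emph{Second derivatives.}
The frames therefore carry the two tangent planes to the same plane. Using
corresponding bases $e_l$, they carry $B_l$ and $E$ to the same skew operators,
which we denote by the same letters. Put
$$b=\sum_l\ip{B_lY_1}{B_lY_2},\qquad q=\ip{EY_1}{Y_2}.$$
We have $\ip{E\eta_1}w=-(\mu-1/\mu)\ip{\xi_1}w\ne0$. So the skew form defined
by $E$ is nonzero on $L$, and $q\ne0$.

Move $x$ and $y$ along geodesics of the two immersed surfaces, with velocities
$e_l$ and $\lambda e_l$. By~\eqref{lapY}, the second derivatives of $Z$, summed
over $l$, equal
$$\ip{\Delta Y_1}{Y_2}+2\lambda b+\lambda^2\ip{Y_1}{\Delta Y_2}
  =-(1-\lambda)^2b+(1-\lambda^2)q .$$
This is positive for some $\lambda$ near $1$. So $(x,y)$ is not a local
maximum.
\end{proof}

By Propositions~\ref{cone} and~\ref{unique}, the cone surface $\Phi(M)$
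determines $T$. By Proposition~\ref{local} it then determines $M$. Thus $\Phi$
is injective.

\section{Surjectivity}\label{s3}

The first step follows the usual approach to spacelike Dirichlet
problems~\cite{bs,ge}. For maximal graphs with finitely many cone points in a
Lorentzian product, compare~\cite{as}.

\begin{proposition}\label{exist}
Every cone surface $D$ carries an admissible solution.
\end{proposition}

\begin{proof}
Let $\Omega\subset D$ be a compact domain with smooth boundary. For
$0<\lambda\le1$ consider solutions of
\begin{equation}\label{dir}
 QT=-\lambda F \text{ in }\Omega,\qquad T=0\text{ on }\partial\Omega,
 \qquad \max|\nabla T|<1 .
\end{equation}
Here $F$ is given by the same formula when $T\le0$. Since $F>0$ when $W=1$,
a solution has no interior minimum, and so it is positive inside $\Omega$.
Write $\lambda F=a(T)W+b(T)$. The functions $a,b$ and their derivatives
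$\dot a,\dot b$ are bounded independently of $\lambda$. We claim that $W$ is
bounded independently of $\lambda$ as well.

The distance $\delta$ to $\partial\Omega$ satisfies $\Delta_\sigma\delta\le C$
in the barrier sense, by Laplacian comparison. Enlarge $C$ so that
$|\lambda F|\le CW$. Let $p(\delta)=p_0e^{-4C\delta}$, with $p_0$ so large that
$p\ge1$ on $\Omega$, and let $u=\int_0^\delta p/\sqrt{1+p^2}$. Then
$$Qu=p'+p\,\Delta_\sigma\delta\le-3Cp<-C\sqrt{1+p^2}$$
in the barrier sense. At an interior maximum of $T-u$ we would have
$W=\sqrt{1+p^2}$ and $QT<-CW$, which is impossible. So $0\le T\le u$, and
$W\le\sqrt{1+p_0^2}$ on $\partial\Omega$.

For the interior bound we work in the metric $\sigma-dT^2$ of the graph. Its
shape operator $S$ has trace $-\lambda F$. Since $\partial_T$ is parallel and
$\sigma$ has curvature one,
\begin{gather*}
 |\nabla T|^2=W^2-1,\qquad \nabla W=S\nabla T,\qquad \Delta T=-\lambda FW,\\
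 \Delta W=W(|S|^2+W^2-1)-\ip{\nabla(\lambda F)}{\nabla T}.
\end{gather*}
Consider a critical point of $\log W+\Lambda T$ with $W>1$, where $\Lambda$ is
a constant. There $S$ has eigenvalues $-\Lambda W$ and $\Lambda W-aW-b$, so the
Laplacian of this function is
$$\Lambda^2+(\Lambda W-aW-b)^2+(1-\dot a-\dot b/W)(W^2-1)-\Lambda(a+bW).$$
For large $\Lambda$ this is positive for all $W\ge1$. The maximum therefore
occurs on $\partial\Omega$ or where $W=1$. As $0\le T\le\pi$, the claim
follows.

Solutions of~\eqref{dir} thus satisfy $|\nabla T|\le1-2\kappa$ for some
$\kappa>0$. They also satisfy a uniform $C^{1,\gamma}$
bound~\cite[Ch.~13]{gt}. Consider the open subset of a large ball in
$C^{1,\gamma}(\Omega)$ where $|\nabla v|<1-\kappa$. On its closure, let
$\mathcal K v$ solve the linear problem
$a^{ij}(\nabla v)\nabla_i\nabla_ju=-F(v,\nabla v)$ with zero boundary values.
The map $\mathcal K$ is compact, and $\lambda\mathcal K$ has no fixed point on
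the boundary for $0\le\lambda\le1$. By Leray--Schauder degree, \eqref{dir} has
a solution with $\lambda=1$.

For this solution $\varphi=1/W>0$ on $\partial\Omega$. Inside, $\varphi$ is
superharmonic for $g$, by Proposition~\ref{local} and~\eqref{lap}. So
$\varphi\ge0$. Also $T\le\delta\le\rho$. Now exhaust $D$ by such domains.
By Lemma~\ref{interior}, a subsequence of the solutions converges to an
admissible solution.
\end{proof}

By Proposition~\ref{local}, the admissible solution gives a \cmc/ immersion of
the universal cover of $D$. It is equivariant under a homomorphism
$\pi_1(D)\to\Isom^+(P)$, which is the \emph{period homomorphism} of the
theorem. We must still show that each vertex opens up into a mirror curve.

\begin{proposition}\label{reflect}
The curvature of this immersion is bounded in terms of $\eps$ and $r_0$.
Its completion for the metric $g$ is a smooth surface meeting $P$ orthogonally
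along its boundary, and reflection in $P$ extends it smoothly.
\end{proposition}

\begin{proof}
All constants and rates below depend only on $\eps$ and $r_0$.

\emph{Step 1: $T/\rho\to1$ as $z\to0$.}
Fix $a>0$ so small that $u_a(r_0)<0$. We claim that $T\ge u_a(\rho)$ on each
cone. If not, a minimizing sequence for $T-u_a$ keeps $\rho$ away from $0$ and
$r_0$. Passing to a limit gives an interior minimum, which is impossible. So
$u_a(\rho)\le T\le\rho$ on the cones. By Lemma~\ref{interior}, $\rho\to0$ as
$z\to0$.

\emph{Step 2: $|A|\le C/z$.}
By~\eqref{lap}, the positive function $N$ satisfies
$$(\Delta+|A|^2-2\eps^2)N=-2\eps^2\varphi\le0 .$$
So the surface is stable. On a stable two-sided \cmc/ surface in a complete
three-manifold with sectional curvature in $[-1,1]$, we have
$|A|\le C/\min(1,d)$, where $d$ is the intrinsic distance to the
boundary~\cite{rst}. Here $g\ge\sigma$ by~\eqref{omega}, so
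$d\ge\rho\ge T\ge2\beta z$.

\emph{Step 3: $c\to0$ as $z\to0$.}
Suppose $c(x)\ge c_0>0$ at a point $x$ of very small height $z$. By Step~2 we
have $c-t\ge c_0/2$ on a $g$-ball about $x$ of radius $\kappa z$, where
$\kappa$ depends on $c_0$. On this ball $\sigma\ge c_0^2g/4$ and $W\le2/c_0$.
Follow a shortest $\sigma$-geodesic from $x$ to a vertex. It stays in the ball
for length at least $c_0\kappa z/2$, and there $|\nabla T|$ is bounded away
from~$1$. Hence $T(x)\le\rho(x)-\kappa'z\le\rho(x)-\kappa'T(x)$, with
$\kappa'>0$ depending on $c_0$. This contradicts Step~1.

\emph{Step 4: $N\le Cz$.}
Choose $z_0$ so that $c\le\frac12$ where $z\le z_0$. There
$|\nabla h|^2\ge\frac34$, and \eqref{lap} gives
$$\Delta\varphi=-2N|\nabla\varphi|^2/|\nabla h|^2\ge-\Lambda|\nabla\varphi|^2$$
for a constant $\Lambda$. So $\psi=e^{\Lambda\varphi}-1$ is subharmonic there.
On the other hand, $\varphi\ge0$ gives $\Delta h\le-2(H^2-\eps^2)h<0$.
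Choose $B>0$ so that $\psi\le Bh$ where $z\ge z_0/2$. By Step~3, $\psi-Bh\to0$
as $z\to0$. If its supremum were positive, passing to a limit would give an
interior maximum with positive Laplacian. Hence $\psi\le Bh$, and so $N\le Cz$.

\emph{Step 5: $|A|\le C$.}
Consider a point of height $z\le z_0$, and the $g$-ball about it whose radius
is a small multiple of $z$. On this ball $|A|\le C/z$ and $0<N\le Cz$, so
$|\Delta N|\le C/z$ by~\eqref{lap}. The interior gradient estimate, at scale
$z$, gives $|\nabla N|\le C$ at the center. Since $\nabla N=A\nabla h$,
$|\nabla h|^2\ge\frac34$ and $\tr A=2H$, all of $A$ is bounded. For $z\ge z_0$
we use Step~2.

\emph{Step 6: reflection.}
Let $x$ have small height. Take normal coordinates $(x_1,x_2)$ on $P$ centered
below $x$, with the $x_2$-axis along the horizontal part of $\nu(x)$.
By Step~5, projection to the $(x_1,z)$-plane has bounded distortion within a
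fixed intrinsic distance of $x$. The sets $\{z\ge\delta\}$ are complete for
$g$. So we can lift straight segments starting at the image of $x$ throughout
a half-disk $\{x_1^2+z^2<\kappa^2,\ z>0\}$ of fixed radius. Near $x$ the
surface is thus a graph $x_2=w(x_1,z)$ over this half-disk, with bounded second
derivatives.

By Step~3, $\partial_zw\to0$ as $z\to0$. The even extension of $w$ is therefore
$C^{1,1}$, and it solves the \cmc/ equation almost everywhere. By elliptic
regularity it is smooth, with uniform estimates. Every nonconvergent Cauchy
sequence for $g$ eventually lies in one of these graphs. So they provide
boundary charts for the completion.
\end{proof}

If the period homomorphism is trivial, the immersion descends to $D$. Its
double is then a bigraph $M$ with $\Phi(M)=D$. Conversely, if $D=\Phi(M)$, the
admissible solution is the one coming from $M$, so the periods are trivial.
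This proves (a). Part (b) follows from (a) and Proposition~\ref{cone}.

\section{Surfaces with finitely many ends}\label{s4}

It remains to prove (c) for $\eps>0$. We order the ends cyclically along
$\partial M^+$. The moduli space has the topology of smooth convergence, on
compact sets, of mirror-symmetric parametrizations by a fixed $k$-punctured
sphere.

We use the following facts about spherical metrics from~\cite{gks2}. The space
$\mathcal D_k$ of $k$-point metrics, topologized by convergence of developing
maps, is a connected $(2k-3)$-manifold. The developed vertices, modulo
rotation, give local coordinates on it. For $k=3$ they give a homeomorphism
onto the space of distinct triples, an open three-ball. Each $k$-point metric
consists of a compact spherical $k$-gon with a \emph{ray of spheres} attached
to each edge. Here a ray is half of the universal cover $U_n$ of $\Sp^2$ minus
two points at distance $n\in(0,\pi]$, cut along a lift of a shortest arc
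between them. In particular, $k$-point metrics are simply connected cone
surfaces.

The next lemma is the reflection argument of~\cite{al,kkms}.

\begin{lemma}\label{alex}
Let $M$ be a connected, noncompact, almost embedded \cmc/ surface in hyperbolic
space, with bounded curvature and at bounded distance from $P$. Then $M$ is a
bigraph.
\end{lemma}

\begin{proof}
Large spheres have mean curvature less than $H$, so they cannot touch $M$ from
inside. The solid bounded by $M$ thus has bounded height too. Let $K$ be the
Killing field of upward translation along a vertical geodesic, and let
$P_\lambda$ be the translates of $P$. For $\lambda>0$, the part of the solid
above $P_\lambda$ is compact.

Apply Alexandrov reflection as $\lambda$ decreases. A first contact at some
$\lambda>0$ would make $M$ symmetric in $P_\lambda$, and hence compact. So the
reflected part lifts into the solid for every $\lambda>0$, and
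$\ip\nu K\le0$ where $z>0$. The same argument applies from below. It follows
that every maximal segment of a $K$-orbit in the solid is symmetric about $P$.
This gives the involution.

The Jacobi field $\ip\nu K$ cannot vanish on an open set, since $M$ is analytic
and the orbits have unbounded height. So it is negative where $z>0$. Choosing
the vertical geodesic through a given point of $M^+$ shows that $c>0$ there.
\end{proof}

Let $M$ be a coplanar $k$-unduloid, with $k\ge2$. Since $c$ changes sign
arbitrarily far out on each end, the involution preserves each end. So $M^+$ is
a disk with $k$ mirror curves, and $\Phi(M)$ is a $k$-point metric. For $k\ge3$
the plane $P$ is unique. Indeed, otherwise $M$ has at most two ideal points.
The lemma then applies to all planes through a geodesic, and $M$ is rotational.

Consider an unduloid of neck radius $r$, and evaluate $h$ and $h'$ at $r$.
Half a neck has length $\pi h$. Its unit tangent $e$ satisfies
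$\nabla'_ee=(h'/h-1)\nu$ and $\nabla'_e\nu=-(h'/h-1)e$. So $Re$ turns in a
fixed plane through the angle $\pi(h'-h)$. We have $\kk=e$ at the start and
$\kk=-e$ at the finish. The two vertices therefore develop to points at
distance $\pi(1-h'+h)$, which is the necksize $n$ of~\eqref{neck}.
The developing map is an infinite covering over the complement of these two
points, so the cone surface is $U_n$.

On a coplanar $k$-unduloid, arcs across an end converge to such a half-neck.
Hence consecutive vertices develop to points whose distance is the necksize of
that end.

We will use the following \emph{convergence principle} twice. Suppose simply
connected cone surfaces $D_j$, with a common $r_0$, converge smoothly on
compact sets to a simply connected cone surface $D$, with $\rho_j\to\rho$.
By Lemma~\ref{interior} and Proposition~\ref{unique}, their admissible
solutions converge to that of $D$. After isometries of $P$, the upper halves
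then converge, by the construction in Proposition~\ref{local}. The charts of
Step~6 have uniform size and estimates. So the bigraphs converge smoothly on
compact sets, including across the mirror curves.

\begin{lemma}\label{ends}
The bigraph $M$ corresponding to a $k$-point metric $D$ is a coplanar
$k$-unduloid.
\end{lemma}

\begin{proof}
The upper half is a disk with $k$ boundary lines, so $M$ is a $k$-punctured
sphere. Identify one ray of $D$ with half of $U_n$. Let $\tau$ be the
generating deck transformation which moves this half into itself. By
uniqueness, $\tau$ induces a translation of the unduloid $U$ of necksize $n$
along its axis.

Viewed through the maps $\tau^j$, the surface $D$ converges to $U_n$. By the
convergence principle, there are $\gamma_j\in\Isom^+(P)$ carrying the
corresponding pieces of $M$ to surfaces which converge to $U$. Successive
pieces overlap, and together they form an annular end of $M$. The $k$ rays give
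all $k$ ends in this way.

To find a fixed axis we use the flux of~\cite{kkms}. For a loop on $M$ and a
Killing field $K$, this is the integral of the conormal component of $K$ along
the loop, minus $2H$ times the flux of $K$ through a spanning disk. It depends
only on the homology class of the loop. By means of the Killing form, we regard
this linear functional of $K$ as itself a Killing field.

By symmetry, the flux of $U$ is a multiple of translation along its axis. It is
nonzero, because its value on that translation is $2\pi h(h'-Hh)$, evaluated at
the neck radius, where $h\le h'$. The isometries $\gamma_j$ carry the flux of
our end to fields converging to the flux of $U$. So the flux of the end is also
a translation field, along some geodesic $\ell$, and $\gamma_j\ell$ converges
to the axis of $U$. Far out, the end is therefore a radial graph about $\ell$,
asymptotic to an unduloid of necksize $n$. In particular $M$ is proper.

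Finally, consider the pairs $(x,\zeta)$ with $x\in\overline{M^+}$ and
$|\zeta|\le z(x)$. Send such a pair to the point at height $\zeta$ on the
vertical geodesic through $x$. Because $c>0$, this immerses a solid with
boundary $M$. Near a mirror curve, in the coordinates of Step~6, the solid is
$\{x_2\ge w\}$. The immersion is proper, since $M$ is proper and $z$ is
bounded, and $\nu$ points into the solid.
\end{proof}

Thus $\Phi$ is a bijection from coplanar $k$-unduloids to $\mathcal D_k$. It is
continuous, since the developing map $G$ is found by integrating $\nabla'$.

To see that the inverse is continuous, fix $D\in\mathcal D_k$. In each cone,
compose the developing map with a diffeomorphism of the image disk which is a
small rotation near the center and the identity near the rim. This moves the
vertices independently, so it yields a neighborhood of $D$ in $\mathcal D_k$.
These metrics have a common $r_0$. They converge smoothly to $D$ as the
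displacements tend to zero, so the convergence principle applies.

When $k=3$, a half-turn about a horizontal geodesic reverses the cyclic order
of the ends. So each triunduloid with labelled ends, up to
orientation-preserving motions, is represented exactly once. This completes
the proof of the theorem.
\qed\bigskip

Three side lengths determine a spherical triple up to rotation and reflection.
The Euclidean necksize bounds of~\cite{gks0} therefore have the following
counterpart.

\begin{corollary}
Fix $H>1$. Numbers $n_1,n_2,n_3\in(0,\pi]$ occur as the necksizes~\eqref{neck}
of a triunduloid in $\Hy^3$ with mean curvature $H$ exactly when
$$n_1+n_2+n_3\le2\pi,\quad n_1\le n_2+n_3,\quad n_2\le n_3+n_1,\quad
  n_3\le n_1+n_2 .$$
There are two such triunduloids if all the inequalities are strict, and one
otherwise. No triunduloid has two cylindrical ends.
\end{corollary}

Part (b) gives many surfaces of infinite topology in both spaces. For instance,
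the universal cover of $\Sp^2$ minus any finite set of at least three points
corresponds to a genus-zero bigraph with infinitely many ends. In positive
genus, part (a) reduces existence to the vanishing of the periods, but we have
not determined for which cone surfaces they vanish. Nor have we addressed
nondegeneracy in $\Hy^3$, or surfaces without a mirror plane.

\end{document}
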